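\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\PP}{\mathbb P}
\begin{document}
\pagestyle{plain}

\title{Chow stability of smooth complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every characteristic, a smooth complete intersection in
projective space is Chow stable unless it is a quadric hypersurface. It follows
that the moduli space of smooth complete intersections of any other
multidegree is quasi-projective. This extends Mumford's theorem on
hypersurfaces and the quasi-projectivity results of Benoist.
\end{abstract}
\maketitle

\section{Introduction}

A basic theorem of geometric invariant theory, due to Mumford
(\cite{MFK}, Proposition 4.2), says that a smooth hypersurface of degree at
least three is stable. In higher codimension the equation is replaced by the
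Chow form. As far as we know, the corresponding question has remained open
even for complete intersections (cf.~\cite{B2}):

\medskip\noindent
{\bf Problem.} {\em Is every smooth complete intersection in $\PP^N$, other
than a quadric hypersurface, Chow stable? Is the moduli space of such
varieties quasi-projective for every multidegree?}

\medskip
Mumford's proof uses the discriminant, and it meets two obstacles here. For
unequal degrees, the discriminant is not an invariant for the linearization
given by the Chow form. For any degrees, the initial forms of the equations
along a one-parameter subgroup need not form a regular sequence, so that their
weights do not determine the weight of the Chow form.

Chow stability is known in special cases, such as elliptic quartic curves
\cite{Mu} and canonical curves of genus four \cite{CJL}. Criteria for complete
intersections were studied by Ferretti \cite{Fe} and Sano \cite{Sa}. The work
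closest to ours is that of Benoist. He showed in \cite{B1} that the moduli
space exists as a separated algebraic space over $\mathbb Z$. In \cite{B2},
using a different compactification of the parameter space, he proved that it
is quasi-projective when all degrees are equal, and in a range of cases with
two distinct degrees which includes codimension two. In characteristic zero,
Viehweg's theory \cite{V} applies when the variety is not Fano. We answer both
questions in general:

\medskip\noindent
{\bf Main Theorem.} {\em Let $X\subset\PP^N$ be a smooth complete
intersection of $c\geq1$ hypersurfaces of degrees $d_1\geq\dots\geq d_c\geq2$,
over an algebraically closed field of any characteristic, and put
$n:=N-c\geq0$. If $X$ is not a quadric hypersurface, then $X$ is Chow stable.

More precisely, for all homogeneous coordinates and all integral weights
$w_0\leq\dots\leq w_N$ with sum zero, the normalized Chow weight $U(X)$
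defined in $(2.2)$ satisfies}
$$
U(X)\;\geq\;\gamma\,w_N,\qquad
\gamma:=\frac{d_c-1-(n+1)/N}{d_c+(d_c-1)\,n/c}.
\leqno{(1.1)}
$$

\medskip
Here $\gamma=0$ for a quadric hypersurface, and $\gamma>0$ in all other cases.
By Fogarty's comparison of Chow and Hilbert points \cite{Fo}, the Hilbert
points of $X$ of large degree are then stable as well. The theorem concerns the
given embedding; it makes no assertion on asymptotic Chow stability or
K-stability. We deduce the following.

\medskip\noindent
{\bf Corollary A.} {\em Let $n\geq1$ and $(d_1,\dots,d_c)\neq(2)$. The coarse
moduli space of smooth complete intersections of this multidegree in $\PP^N$
is a quasi-projective scheme, over $\mathbb Z$ and over any algebraically
closed field.}

\medskip\noindent
{\bf Corollary B.} {\em Over $\mathbb C$, every $X$ as in Main Theorem, other
than a quadric hypersurface, is balanced in suitable linear coordinates. These
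are unique up to unitary transformations and scalars.}

\medskip
Our argument has a parallel in the energy-theoretic view of stability taken by Mabuchi
\cite{Ma}, which builds on Zhang \cite{Z}. There the logarithm of the Chow norm
serves as the energy, and stability is read off from its slope at infinity
along one-parameter subgroups. In \cite{Ma} the slope is controlled by means of
almost balanced metrics, which come from a metric of constant scalar curvature
as the degree of the embedding grows. No such metric is given in our
situation, and the embedding is fixed. We regard the slope itself as
the logarithm of a Chow norm, taken over a field of Laurent series, and follow
this energy as the equations of $X$ are imposed one at a time. The balanced
metric is then obtained as a consequence.

The main new step is the following estimate (Lemma 4.7). Let $X$ be cut out on
a partial intersection $Y$ by the last equation, of degree $d$, and let $H$ be
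a generic hyperplane. Then the smoothness of $X$ forces
$$
d\,U(X)\;\geq\;(d-1)\,U(Y\cap H)+U(Y)-w_N .
\leqno{(1.2)}
$$
The proof does not require the limit of $X$ to be a complete intersection.
Since the right-hand side involves one equation fewer, (1.2) makes an
induction possible.

\medskip
Section 2 recalls Chow stability and its relation to the Chow norm. In Section
3 we construct the sections of $X$ and of its partial intersections over which
the induction runs. Section 4 compares their Chow norms, and Section 5
completes the proof of Main Theorem. The corollaries, and a slope inequality
for families, are derived in Section 6. The Appendix contains the form of
Hensel's lemma that we use.

\section{Chow stability}

Let $k$ be an algebraically closed field. Fix homogeneous coordinates
$z_0,\dots,z_N$ on $\PP^N$ and integers $w_0\leq\dots\leq w_N$. We write
$\Res$ for the resultant of $N+1$ forms of positive degree. It vanishes exactly
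when the forms have a common zero, and it is symmetric up to sign. We use the
Poisson formula in the following form (see \cite{J}).

\medskip\noindent
{\bf Fact 2.1.} {\em Let $G_1,\dots,G_N$ be forms over an algebraically closed
field with finitely many common zeros in $\PP^N$, and let $\delta$ be the
product of their degrees. Then there are nonzero vectors $p_1,\dots,p_\delta$,
representing these zeros with their multiplicities, such that
$$
\Res(G_1,\dots,G_N,G)=\pm\,G(p_1)\cdots G(p_\delta)
$$
for every form $G$ of positive degree.}

\medskip
Let $Z\subset\PP^N$ be a subscheme of pure dimension $m\geq-1$, defined over an
extension of $k$ by forms $G_1,\dots,G_{N-m}$. Dimension $-1$ means that $Z$ is
empty. Let $\delta$ be the product of the degrees of these forms. With
indeterminates $u_{ir}$, the {\it Chow form} of $Z$ is the nonzero polynomial
$$
R_Z(u):=\Res\Bigl(G_1,\dots,G_{N-m},\ \sum_r u_{0r}z_r,\ \dots,\
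\sum_r u_{mr}z_r\Bigr).
$$
Up to a constant factor it depends only on the cycle of $Z$. It is homogeneous
of degree $\delta$ in each group $(u_{i0},\dots,u_{iN})$. Giving $u_{ir}$ the
weight $w_r$, we put
$$
U(Z):=\frac1\delta\,\max\{\text{weights of the monomials occurring in }R_Z\}.
\leqno{(2.2)}
$$
Thus $\delta\,U(Z)$ is the Chow weight in the convention of \cite{EF}, and
$U(Z)=0$ if $m=-1$. Multiplying all $w_r$ by a positive integer multiplies
$U(Z)$ by that integer. Adding $t$ to all $w_r$ adds $(m+1)t$ to $U(Z)$.

\medskip\noindent
{\em Definition $2.3$.} A complete intersection $X$ over $k$ is {\it Chow
stable} if the $\operatorname{SL}(N+1)$-orbit of $R_X$ is closed and the
stabilizer of $R_X$ is finite.

\medskip
By the Hilbert--Mumford criterion (\cite{MFK}, Theorem 2.1), $X$ is Chow stable
if and only if $U(X)>0$ for all coordinates and all weights which have sum zero
and are not all zero. For such weights $w_N>0$. Hence it suffices to prove
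(1.1).

Suppose for a moment that $k=\mathbb C$, and let $\|\cdot\|_{\rm CH}$ be the
Chow norm of \cite{Z}. The energy of $X$ along the one-parameter subgroup is
$$
f(s):=\log\bigl\|R_X\bigl((e^{sw_r}u_{ir})_{i,r}\bigr)\bigr\|_{\rm CH},
\qquad s\in\mathbb R .
$$
It is convex by \cite{Z}. Since the Chow norm is comparable to any Hermitian
norm, the decomposition of $R_X$ into weight vectors gives
$$
\lim_{s\to+\infty}\dot f(s)=\delta\,U(X),
\leqno{(2.4)}
$$
as in the proof of Lemma 4.8 of \cite{Ma}. So (1.1) bounds from below the
slope of the energy at infinity in every direction. In Section 4 we treat $e^s$
as a formal variable, which allows any characteristic.

\section{Generic sections of a complete intersection}

From now on, $X=\{f_1=\dots=f_c=0\}$ is as in Main Theorem, with
$\deg f_i=d_i$. Put
$$
g_j:=f_j+\sum_{i>j}q_{ji}f_i,\qquad j=1,\dots,c,
\leqno{(3.1)}
$$
where $q_{ji}$ is the generic form of degree $d_j-d_i\geq0$. Let
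$h_1,\dots,h_{N+1}$ be generic linear forms. Here {\it generic} means that all
the coefficients of the $q_{ji}$ and the $h_i$ are independent indeterminates.
Let $K_0$ be the field they generate over $k$. The $g_j$ generate the same ideal
as the $f_j$.

\medskip\noindent
{\em Definition $3.2$.} A triple $(a,b,l)$ of integers with $a\geq0$,
$0\leq b\leq N$ and $0\leq l\leq c$ is {\it admissible} if
$$
m:=b-a-l\geq-1\qquad\text{and}\qquad N-b\leq a+c-l .
$$
We call $m$ the dimension of the triple. We denote by $Z(a,b,l)$ the subscheme
of $\PP^N$ defined over $K_0$ by the $N-m$ forms
$$
z_{b+1},\dots,z_N,\quad h_1,\dots,h_a,\quad g_1,\dots,g_l .
\leqno{(3.3)}
$$

\medskip
In particular, $(0,N,c)$ is admissible and $Z(0,N,c)=X$. The hyperplanes
$z_r=0$ may be very special with respect to $X$. The last inequality in
Definition 3.2 allows one of them for each generic hyperplane that is added, and
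one for each equation that is dropped.

\medskip\noindent
{\bf Lemma 3.4.} {\em For an admissible triple, $Z:=Z(a,b,l)$ has pure
dimension $m$. At every geometric point of $Z\cap X$, the differentials of the
forms $(3.3)$ are linearly independent.}

\medskip\noindent
{\em Proof$:$} We first recall the classical fact that the conormal map of a
smooth complete intersection is finite (cf.~\cite{FL}). Let $C$ be the variety
of pairs $(x,[\xi])$, where $x\in X$ and $\xi=\sum_i\xi_i\,d_xf_i$ is a nonzero
linear form. Since $X$ is smooth, $C$ is the bundle of lines in
$\bigoplus_i\mathcal O_X(1-d_i)$. The map $(x,[\xi])\mapsto[\xi]$ to the dual
projective space pulls $\mathcal O(1)$ back to the tautological line bundle of
$C$. This line bundle is ample because all $d_i\geq2$, so the map is finite.
Consequently the set
$$
B:=\{(x,[\xi])\in C\,;\ \xi\in\langle z_{b+1},\dots,z_N\rangle\}
$$
is empty if $b=N$, and has dimension at most $N-b-1$ otherwise. In either case,
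it is empty or
$$
\dim B<a+c-l .
\leqno{(3.5)}
$$

Fix $(x,[\xi])\in B$. On the coefficients of the $q_{ji}$ and the $h_i$, impose
the conditions
$$
h_1(x)=\dots=h_a(x)=0,\qquad \xi\in\langle d_xg_1,\dots,d_xg_l\rangle .
\leqno{(3.6)}
$$
We claim that they define a set which is empty or of codimension at least
$a+c-l$. The first group gives $a$ independent conditions on the $h_i$. For the
second, note that
$$
d_xg_j=d_xf_j+\sum_{i>j}q_{ji}(x)\,d_xf_i .
$$
If $\xi=\sum_{j\leq l}\eta_j\,d_xg_j$, then $\eta\neq0$, and $\eta$ is
determined by $\xi_1,\dots,\xi_l$ and the $q_{ji}$ with $i\leq l$. The remaining
equations
$$
\xi_i=\sum_{j\leq l}\eta_j\,q_{ji}(x),\qquad l<i\leq c,
$$
are $c-l$ independent affine conditions on the $q_{ji}$ with $i>l$. This proves
the claim.

By (3.5), for generic coefficients no point of $B$ satisfies (3.6). Now
$d_xg_1,\dots,d_xg_l$ are independent at each point $x$ of $X$. It follows that
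the differentials of $z_{b+1},\dots,z_N,g_1,\dots,g_l$ are independent at every
point of $Z\cap X$. Consider the open part of the common zero scheme of these
forms on which their differentials are independent. It is smooth, and is defined
without reference to the $h_i$. Bertini's theorem for hyperplane sections, which
holds in every characteristic, shows that $h_1,\dots,h_a$ cut it transversally.
This proves the second assertion. It also shows that $Z$ has dimension $m$ at
each point of $Z\cap X$, and that $Z\cap X$ is empty if $m=-1$.

Next fix a point $x\notin X$ with $z_{b+1}(x)=\dots=z_N(x)=0$, and let $i$ be
the largest index with $f_i(x)\neq0$. If $i\leq l$, then
$g_i(x)=f_i(x)\neq0$, and $x\notin Z$ for all values of the coefficients. If
$i>l$, then $g_1(x)=\dots=g_l(x)=0$ are $l$ independent conditions, as one sees
by varying $q_{1i},\dots,q_{li}$. The $h_i$ give $a$ further conditions. Such
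points $x$ lie in a space of dimension $b$, so that
$\dim(Z\setminus X)\leq b-a-l=m$.

Finally, $Z$ is defined by $N-m$ equations. Hence it has pure dimension $m$.
\qed

\medskip
For admissible triples we write $U(a,b,l):=U(Z(a,b,l))$. If $l=0$ and $m\geq0$,
the Chow form is, up to sign, the determinant of the coefficients of
$z_0,\dots,z_b$ in $h_1,\dots,h_a$ and the $m+1$ forms $\sum_ru_{ir}z_r$. All
maximal minors of the coefficient matrix of $h_1,\dots,h_a$ are nonzero. The
Laplace expansion therefore gives
$$
U(a,b,0)=w_a+w_{a+1}+\dots+w_b .
\leqno{(3.7)}
$$

\section{The Chow norm of an intersection}

Let $K:=K_0(u_{ir}\,;\,0\leq i,r\leq N)$, and let $\Omega$ be an algebraic
closure of the field $K((T^{-1}))$. We give $\Omega$ the non-Archimedean
absolute value which is trivial on $K$ and satisfies $\log|T|=1$. Its residue
field is an algebraic closure of $K$. For $0\neq p\in\Omega^{N+1}$, put
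$$
p^w:=(T^{w_0}z_0(p),\dots,T^{w_N}z_N(p)),\qquad
\|p\|:=\max_r|z_r(p)|,\qquad\|p\|_w:=\|p^w\| .
$$
The {\it reduction} of $p$ is the point $\bar p$ of $\PP^N$ over the residue
field obtained by scaling $p$ to norm one and reducing its coordinates. Define
linear forms
$$
L_i:=\sum_{r=0}^Nu_{ir}T^{w_r}z_r,\qquad i=0,\dots,N .
$$
If $Z$ is defined over $K_0$ by $G_1,\dots,G_{N-m}$ as in Section 2, then (2.2)
reads
$$
\delta\,U(Z)=\log|\Res(G_1,\dots,G_{N-m},L_0,\dots,L_m)| .
\leqno{(4.1)}
$$
Any $m+1$ of the $L_i$ may be used here. The right-hand side is the logarithm
of the Chow norm over $\Omega$, and is the algebraic counterpart of the slope
(2.4).

We shall use the following remark several times. Let $K'\subset K$ be generated
over $k$ by some of the indeterminates, and let $[p]\in\PP^N(\Omega)$ be
algebraic over $K'(T)$. Then the reductions of $p$ and $p^w$ are algebraic over
$K'$. Hence a generic form whose coefficients are among the other
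indeterminates vanishes at neither of these reductions.

Let $(a,b,l)$ be admissible of dimension $m\geq0$. Put $Z:=Z(a,b,l)$, and let
$\delta:=d_1\cdots d_l$. The generic forms $L_1,\dots,L_m$ cut $Z$ in a finite
set. Let $p_1,\dots,p_\delta$ be the vectors given by Fact 2.1 for the forms
(3.3) together with $L_1,\dots,L_m$. We call them the {\it section points} of
$Z$. By the remark above, $|L_0(p_j)|=\|p_j\|_w$ and $|h_{a+1}(p_j)|=\|p_j\|$.
Thus (4.1) and Fact 2.1 give
\begin{align*}
\delta\,U(a,b,l)&=\sum_j\log\|p_j\|_w,\tag{4.2}\\
\delta\,U(a+1,b,l)&=\sum_j\log\|p_j\|.\tag{4.3}
\end{align*}
Note that $(a+1,b,l)$ is again admissible. In the same way, let $G$ be a form of
positive degree over $K_0$ such that $Z\cap\{G=0\}$ has dimension $m-1$. Then
$$
(\deg G)\,\delta\;U(Z\cap\{G=0\})=\sum_j\log|G(p_j)| .
\leqno{(4.4)}
$$
Formulas of this kind are standard in the theory of heights of cycles
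(cf.~\cite{P}, \cite{Z}). The next lemma is of the type used by Evertse and
Ferretti \cite{EF}.

\medskip\noindent
{\bf Lemma 4.5.} {\em Let $(a,b,l)$ be admissible of dimension $m\geq0$. Then
\begin{enumerate}
\item[(i)] $U(a,b,l)\geq w_a+U(a+1,b,l)$;
\item[(ii)] $U(a,b,l)\geq w_b+U(a,b-1,l)$, provided that $(a,b-1,l)$ is
admissible.
\end{enumerate}}

\medskip\noindent
{\em Proof$:$} Let $p$ be a section point. The coefficients of
$z_0,\dots,z_{a-1}$ in $h_1,\dots,h_a$ form an invertible matrix over $K_0$.
Hence $z_0(p),\dots,z_{a-1}(p)$ are $K_0$-linear combinations of
$z_a(p),\dots,z_N(p)$. The absolute value is trivial on $K_0$, so that
$\|p\|=|z_r(p)|$ for some $r\geq a$. Therefore $\|p\|_w\geq e^{w_a}\|p\|$, and
(i) follows from (4.2) and (4.3). For (ii), use $\|p\|_w\geq e^{w_b}|z_b(p)|$
and apply (4.4) with $G=z_b$. \qed

\medskip
The following pointwise estimate is where the smoothness of $X$ is decisive. It
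says that the section points of a partial intersection cannot come too close to
the next hypersurface.

\medskip\noindent
{\bf Lemma 4.6.} {\em Let $(a,b,l)$ be admissible of dimension $m\geq0$, with
$l\geq1$. Then every section point $p$ of $Y:=Z(a,b,l-1)$ satisfies}
$$
|g_l(p)|\;\geq\;e^{-w_b}\,\|p\|^{\,d_l-1}\,\|p\|_w .
$$

\medskip\noindent
{\em Proof$:$} The triple $(a,b,l-1)$ is admissible of dimension $m+1$. Thus $p$
lies on $Y$, and
$$
L_1(p)=\dots=L_{m+1}(p)=0 .
$$
Put $Z:=Z(a,b,l)=Y\cap\{g_l=0\}$. Both sides of the inequality are homogeneous
of degree $d_l$ in $p$, so we may assume $\|p\|=1$. Every vector $v$ with
$z_{b+1}(v)=\dots=z_N(v)=0$ satisfies $\|v\|_w\leq e^{w_b}\|v\|$. Suppose, for
contradiction, that
$$
|g_l(p)|\;<\;e^{-w_b}\|p\|_w\quad(\leq1).
$$

\smallskip
{\em Step $1$: the reduction $\bar p$ lies in $Z\cap X$.} We have
$\bar p\in Y$ and $g_l(\bar p)=0$, so that $\bar p\in Z$. Let $K'$ be generated
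over $k$ by all the indeterminates except the coefficients of the $q_{li}$,
$i>l$. Neither the equations of $Y$ nor the $L_i$ involve these coefficients.
Hence $[p]$ is algebraic over $K'(T)$, and $\bar p$ is algebraic over $K'$. In
the relation
$$
f_l(\bar p)+\sum_{i>l}q_{li}(\bar p)\,f_i(\bar p)=0,
$$
the $q_{li}(\bar p)$ are nonzero linear forms in disjoint sets of indeterminates
over the algebraic closure of $K'$. It follows that
$f_l(\bar p)=\dots=f_c(\bar p)=0$. Since $g_j(\bar p)=0$ for $j<l$, descending
induction on $j$ in (3.1) shows that all $f_j$ vanish at $\bar p$.

\smallskip
{\em Step $2$: moving $p$ onto $Z$.} By Step 1 and Lemma 3.4, the equations
(3.3) of $Z$ have independent differentials at $\bar p$. All of them except
$g_l$ vanish at $p$. By the Appendix, there is a vector $p'\in\Omega^{N+1}$
satisfying all these equations with $\|p'-p\|\leq|g_l(p)|$. The coordinates
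$z_{b+1},\dots,z_N$ of $p'-p$ vanish, and hence
$$
\|p'-p\|_w\;\leq\;e^{w_b}|g_l(p)|\;<\;\|p\|_w .
$$
In particular, $p^w$ and $(p')^w$ have the same reduction, say $y$.

\smallskip
{\em Step $3$: a dimension count.} Let $Z^w$ be the image of $Z$ under
$v\mapsto v^w$. It is a subscheme of $\PP^N$ over $K_0(T)$. Take its closure
over the local ring of $K_0[T^{-1}]$ at $T^{-1}=0$. This closure is flat, so its
special fiber $Z_0\subset\PP^N_{K_0}$ has dimension $m$. The reduction of every
$\Omega$-point of $Z^w$ lies in $Z_0$. Since $y$ is the reduction of $(p')^w$,
we have $y\in Z_0$. Since $y$ is also the reduction of $p^w$, we have
$$
\sum_ru_{ir}\,z_r(y)=0,\qquad i=1,\dots,m+1 .
$$
But the $u_{ir}$ are indeterminates over $K_0$, and $m+1$ generic hyperplanes
have no common point on the $m$-dimensional scheme $Z_0$. This is the desired
contradiction. \qed

\medskip
We can now prove (1.2) for all admissible triples.

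\medskip\noindent
{\bf Lemma 4.7.} {\em Let $(a,b,l)$ be admissible of dimension $m\geq0$, with
$l\geq1$, and put $d:=d_l$. Then}
$$
d\,U(a,b,l)\;\geq\;(d-1)\,U(a+1,b,l-1)+U(a,b,l-1)-w_b .
$$

\medskip\noindent
{\em Proof$:$} Take logarithms in Lemma 4.6 and average over the section points
of $Y=Z(a,b,l-1)$. By (4.4) with $G=g_l$, the average of $\log|g_l(p)|$ is
$d\,U(a,b,l)$. By (4.3) and (4.2), the averages of $\log\|p\|$ and
$\log\|p\|_w$ are $U(a+1,b,l-1)$ and $U(a,b,l-1)$, respectively. \qed

\section{Proof of Main Theorem}

Let $(a,b,l)$ be admissible of dimension $m\geq0$, and let $\bar w$ be the mean
of $w_a,\dots,w_b$. We shall prove, for all weights, that
$$
U(a,b,l)\;\geq\;(m+1)\,\bar w .
\leqno{(5.1)}
$$
If $l\geq1$, we shall prove the stronger inequality
$$
\Bigl(d+\frac{(d-1)m}{l}\Bigr)\bigl(U(a,b,l)-(m+1)\bar w\bigr)
\;\geq\;\Bigl(d-1-\frac{m+1}{m+l}\Bigr)(w_b-\bar w),
\leqno{(5.2)}
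$$
where $d:=d_l$. This does imply (5.1), because $d\geq2$, $m+1\leq m+l$ and
$w_b\geq\bar w$. For $(a,b,l)=(0,N,c)$ and weights with sum zero, (5.2) is
exactly (1.1).

We argue by induction on $b-a=m+l$. If $l=0$, then (5.1) is an equality by
(3.7). This includes the initial case $b-a=0$. So let $l\geq1$. After
multiplying all weights by $b-a+1$ and subtracting a common integer from them,
we may assume $\bar w=0$. Put
$$
\tau:=\frac{w_a+w_b}{m+l-1}\quad\text{if }m\geq1,\qquad
\tau:=0\quad\text{if }m=0 .
$$
For $m\geq1$, the mean of $w_{a+1},\dots,w_{b-1}$ is then $-\tau$. The mean of
$w_a,\dots,w_{b-1}$ is $-w_b/(m+l)$.

\medskip
We first remove an equation. The triples $(a,b-1,l-1)$ and $(a+1,b-1,l-1)$ are
admissible, of dimensions $m$ and $m-1$. By the induction hypothesis, and since
$U=0$ in dimension $-1$,
$$
U(a,b-1,l-1)\geq-\frac{m+1}{m+l}\,w_b,\qquad
U(a+1,b-1,l-1)\geq-m\tau .
$$
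Lemma 4.5 (ii) now gives
$$
U(a,b,l-1)-w_b\geq-\frac{m+1}{m+l}\,w_b,\qquad
U(a+1,b,l-1)\geq w_b-m\tau .
$$
Substituting these in Lemma 4.7, we obtain
$$
d\,U(a,b,l)\;\geq\;\Bigl(d-1-\frac{m+1}{m+l}\Bigr)w_b-(d-1)\,m\,\tau .
\leqno{(5.3)}
$$
If $m=0$, this is already (5.2).

\medskip
If $m\geq1$, we also cut by two hyperplanes while keeping all the equations. The
triples $(a+1,b,l)$ and $(a+1,b-1,l)$ are admissible, of dimensions $m-1$ and
$m-2$. By both parts of Lemma 4.5 and the induction hypothesis,
\begin{align*}
U(a,b,l)\;&\geq\;w_a+w_b+U(a+1,b-1,l)\tag{5.4}\\
&\geq\;(m+l-1)\tau-(m-1)\tau\;=\;l\,\tau .
\end{align*}
Multiply (5.4) by $(d-1)m/l$ and add it to (5.3). The terms containing $\tau$
cancel, and we obtain (5.2). This completes the induction.

\medskip
Thus (1.1) holds. We have $(n+1)/N\leq1$, with equality only for $c=1$. Hence
$\gamma>0$ unless $c=1$ and $d_1=2$. By the criterion stated after Definition
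2.3, Main Theorem follows. \qed

\medskip\noindent
{\em Remark $5.5$.} Equality can occur in (1.1). For a smooth plane cubic
$z_0^2z_2=z_1^3+\alpha z_1z_2^2+\beta z_2^3$ and $w=(-4,-1,5)$, we have
$U(X)=1$ and $\gamma=1/5$. For four general points in $\PP^2$, two of them on
the line $z_2=0$, and $w=(-1,-1,2)$, we have $U(X)=1/2$ and $\gamma=1/4$.

\section{Applications}

\noindent
{\em Proof of Corollary $A$$:$} We work over $\mathbb Z$; the argument over a
field is the same. Let $\mathcal H$ be the open subscheme of the Hilbert scheme
which parametrizes smooth complete intersections of the given multidegree. By
\cite{B1}, the quotient stack of $\mathcal H$ by $\operatorname{PGL}(N+1)$ has a
coarse moduli space $M$, which is a separated algebraic space of finite type.

The Chow form defines an equivariant morphism from $\mathcal H$ to a projective
space $P$. It is injective on geometric points, and by Main Theorem its image
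lies in the stable locus $P^s$. By Seshadri \cite{Se}, $P^s$ is open and has a
quasi-projective quotient $Q$ whose geometric points are the orbits. The induced
morphism $M\to Q$ is separated, of finite type, and injective on geometric
points. It is therefore quasi-affine, by Zariski's main theorem for algebraic
spaces. Hence $M$ is a quasi-projective scheme. \qed

\medskip\noindent
{\em Proof of Corollary $B$$:$} Recall that $X$ is {\it balanced} in the
coordinates $z_r$ if the matrix
$$
\Bigl(\int_X\frac{z_r\bar z_s}{\sum_t|z_t|^2}\,\omega_{\rm FS}^n\Bigr)_{r,s}
$$
is scalar. By Zhang \cite{Z} (see also Luo \cite{L}), this is the condition for
a critical point of the logarithm of the Chow norm on
$\operatorname{SL}(N+1,\mathbb C)/\operatorname{SU}(N+1)$, and for a Chow stable
variety there is exactly one critical point. So the assertion follows from Main
Theorem. \qed

\medskip
Finally, (1.1) gives an inequality of Cornalba--Harris type (\cite{CH},
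\cite{Bo}) with an explicit additional term. No condition is imposed on the
special fibers.

\medskip\noindent
{\bf Corollary 6.1.} {\em Let $E$ be a vector bundle of rank $N+1$ on a smooth
complex projective curve $S$, with slope $\mu$ and largest Harder--Narasimhan
slope $\mu_{\max}$. Let $\PP(E)$ be its bundle of one-dimensional quotients, and
put $\zeta:=c_1(\mathcal O_{\PP(E)}(1))$. Let $\mathcal X\subset\PP(E)$ be a
closed subvariety whose general fiber over $S$ is a smooth complete intersection
of multidegree $(d_1,\dots,d_c)$. Then}
$$
\frac{\zeta^{\,n+1}\cdot\mathcal X}{d_1\cdots d_c}\;\geq\;
(n+1)\,\mu+\gamma\,(\mu_{\max}-\mu).
$$

\medskip\noindent
{\em Proof$:$} Put $\delta:=d_1\cdots d_c$. The Chow forms of the fibers define
a homomorphism
$$
R:(\operatorname{Sym}^\delta E)^{\otimes(n+1)}\to\Lambda,
$$
where $\Lambda$ is the Deligne pairing of $n+1$ copies of $\mathcal O(1)$ along
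$\mathcal X\to S$. This is a line bundle of degree $\zeta^{n+1}\cdot\mathcal X$
(\cite{Z}, \S1).

At a general point of $S$, choose a basis $z_0,\dots,z_N$ of $E$ adapted to the
Harder--Narasimhan filtration, and let $w_r$ be the corresponding slopes. By
homogeneity, (2.2) and (1.1) extend to rational weights. Let $X$ be the fiber at
this point. The monomials of weight at least $\delta\,U(X)$ span the fiber of a
subbundle of $(\operatorname{Sym}^\delta E)^{\otimes(n+1)}$, determined by the
filtration. In characteristic zero, tensor products and symmetric powers of
semistable bundles are semistable. Hence this subbundle is a successive
extension of semistable bundles of slopes at least $\delta\,U(X)$. By (2.2), $R$
does not vanish on it, so that $\deg\Lambda\geq\delta\,U(X)$. It remains to apply
(1.1) to the weights $w_r-\mu$. \qed

\section{Appendix}

For completeness, we prove the version of Hensel's lemma used in Lemma 4.6. Let
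$\Phi=(\Phi_1,\dots,\Phi_\nu)$ be polynomials in $z_0,\dots,z_N$ with
coefficients in $K$. Let $p\in\Omega^{N+1}$ satisfy $\|p\|\leq1$ and
$\varepsilon:=\|\Phi(p)\|<1$, and assume that the Jacobian matrix $J$ of $\Phi$
at $p$ has rank $\nu$ over the residue field. We claim that there is a vector
$p'$ with
$$
\Phi(p')=0,\qquad\|p'-p\|\leq\varepsilon .
\leqno{(7.1)}
$$

The coordinates of $p$ lie in a finite extension of $K((T^{-1}))$, which is
complete. Some maximal minor of $J$ is a unit in its valuation ring, so $J$ has
a right inverse $A$ with entries in that ring. If $\|x-p\|\leq\varepsilon$ and
$\|v\|\leq\varepsilon$, then expanding the polynomials gives
$$
\|\Phi(x+v)-\Phi(x)-Jv\|\;\leq\;\varepsilon\,\|v\| .
$$
Define $x_0:=p$ and $x_{i+1}:=x_i-A\,\Phi(x_i)$. By induction,
$\|x_i-p\|\leq\varepsilon$ and $\|\Phi(x_i)\|\leq\varepsilon^{i+1}$. Hence the
$x_i$ converge, and their limit satisfies (7.1).

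\begin{thebibliography}{MFK}

\bibitem[B1]{B1} O.~Benoist, {\em S\'eparation et propri\'et\'e de
Deligne--Mumford des champs de modules d'intersections compl\`etes lisses},
J. London Math. Soc. {\bf 87} (2013), 138--156.

\bibitem[B2]{B2} O.~Benoist, {\em Quelques espaces de modules d'intersections
compl\`etes lisses qui sont quasi-projectifs}, J. Eur. Math. Soc. {\bf 16}
(2014), 1749--1774.

\bibitem[Bo]{Bo} J.-B.~Bost, {\em Semi-stability and heights of cycles},
Invent. Math. {\bf 118} (1994), 223--253.

\bibitem[CH]{CH} M.~Cornalba and J.~Harris, {\em Divisor classes associated to
families of stable varieties, with applications to the moduli space of curves},
Ann. Sci. \'Ecole Norm. Sup. {\bf 21} (1988), 455--475.

\bibitem[CJL]{CJL} S.~Casalaina-Martin, D.~Jensen and R.~Laza, {\em The
geometry of the ball quotient model of the moduli space of genus four curves},
Contemp. Math. {\bf 564} (2012), 107--136.

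\bibitem[EF]{EF} J.-H.~Evertse and R.~G.~Ferretti, {\em A generalization of the
Subspace Theorem with polynomials of higher degree}, in Diophantine
Approximation, Dev. Math. {\bf 16}, Springer, 2008, 175--198.

\bibitem[Fe]{Fe} R.~G.~Ferretti, {\em Diophantine approximations and toric
deformations}, Duke Math. J. {\bf 118} (2003), 493--522.

\bibitem[FL]{FL} W.~Fulton and R.~Lazarsfeld, {\em Connectivity and its
applications in algebraic geometry}, Lecture Notes in Math. {\bf 862},
Springer, 1981, 26--92.

\bibitem[Fo]{Fo} J.~Fogarty, {\em Truncated Hilbert functors}, J. Reine Angew.
Math. {\bf 234} (1969), 65--88.

\bibitem[J]{J} J.-P.~Jouanolou, {\em Le formalisme du r\'esultant}, Adv. Math.
{\bf 90} (1991), 117--263.

\bibitem[L]{L} H.~Luo, {\em Geometric criterion for Gieseker--Mumford stability
of polarized manifolds}, J. Differential Geom. {\bf 49} (1998), 577--599.

\bibitem[Ma]{Ma} T.~Mabuchi, {\em K-stability of constant scalar curvature
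polarization}, arXiv:0812.4093.

\bibitem[MFK]{MFK} D.~Mumford, J.~Fogarty and F.~Kirwan, {\em Geometric
Invariant Theory}, 3rd ed., Springer, 1994.

\bibitem[Mu]{Mu} D.~Mumford, {\em Stability of projective varieties}, Enseign.
Math. {\bf 23} (1977), 39--110.

\bibitem[P]{P} P.~Philippon, {\em Crit\`eres pour l'ind\'ependance
alg\'ebrique}, Publ. Math. IH\'ES {\bf 64} (1986), 5--52.

\bibitem[Sa]{Sa} Y.~Sano, {\em On stability criterion of complete
intersections}, J. Geom. Anal. {\bf 14} (2004), 533--544.

\bibitem[Se]{Se} C.~S.~Seshadri, {\em Geometric reductivity over arbitrary
base}, Adv. Math. {\bf 26} (1977), 225--274.

\bibitem[V]{V} E.~Viehweg, {\em Quasi-projective Moduli for Polarized
Manifolds}, Springer, 1995.

\bibitem[Z]{Z} S.~Zhang, {\em Heights and reductions of semi-stable varieties},
Compositio Math. {\bf 104} (1996), 77--105.

\end{thebibliography}
\end{document}
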